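\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\uV}{\underline{V}}
\newcommand{\uw}{\underline{w}}
\newcommand{\Dt}{\widetilde{D}}

\begin{document}
\title[Breakdown criteria for the relativistic Euler equations]{The relativistic Euler equations: Breakdown criteria for large solutions and the absence of shocks in stiff fluids}
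\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify quantities that must blow up at the first singularity of a smooth solution to the relativistic Euler equations, with no assumption of smallness or symmetry. For an arbitrary equation of state, a solution with values in a compact set of states stays smooth as long as its expansion, vorticity and entropy gradient belong to $L^1_tL^\infty_x$. Nothing is assumed about the shear or the pressure gradient. For stiff fluids, whose speed of sound is the speed of light, the expansion can be removed from this list. A barotropic stiff fluid therefore obeys the Beale--Kato--Majda criterion of incompressible flow, and it cannot form a shock with bounded vorticity. This proves Majda's conjecture on totally linearly degenerate systems for planar and for swirl-free axisymmetric flows of such a fluid, with large data and arbitrary vorticity. We also show that planar periodic flows of amplitude $\varepsilon$ remain smooth for times of order $\varepsilon^{-2}$.
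\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:INTRO}

The relativistic Euler equations govern the perfect fluids of cosmology, astrophysics and heavy-ion physics. Their smooth solutions often have finite lifespans. In more than one spatial dimension, most of what is known about the singularities comes from constructions, in which data near a special solution are followed up to blowup. In this article we go in the opposite direction. We start from an \emph{arbitrary} smooth solution and produce a short list of quantities, one of which must blow up when the solution breaks down. Theorem~\ref{T:ROUGH} summarizes the results, and Sect.\,\ref{S:MAIN} contains the precise statements.

Our starting point is the work of Disconzi and Speck \cite{DS}. They split the equations into a wave part and a transport part, the latter carrying the vorticity and the entropy. They also located the terms that drive shock formation inside the covariant wave operator of the acoustical metric. Their analysis suggests two questions about large solutions.
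\begin{quote}
Is every singularity of the wave part detected by a single scalar, the rate of compression of the fluid? If the shock-driving terms are absent, can the wave part become singular at all, in the presence of vorticity?
\end{quote}
For solutions with values in a compact set of states, we answer the first question affirmatively for every equation of state. We answer the second negatively for stiff fluids.

As in \cite[Section~9]{DS}, we work on $\R\times\T^3$ with the Minkowski metric. By finite speed of propagation and scaling, our breakdown criteria also apply on $\R^{1+3}$ to data that are constant outside a compact set.

\subsection{Rough statement of the results}

We use the following terminology, which is made precise in Sect.\,\ref{S:SETUP}.
\begin{itemize}
\item $\Theta=\partial_\kappa u^\kappa$ is the \emph{expansion} of the four-velocity $u$. It is proportional to the rate of change of the density along the flow lines.
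\item $\varpi$ is the vorticity and $S$ is the entropy gradient.
\item A solution is \emph{confined} if its values stay in a compact set of states. This excludes, for example, vacuum and unbounded Lorentz factors.
\item A fluid is \emph{stiff} if its speed of sound equals the speed of light. The basic example is $p=\rho$.
\end{itemize}

\begin{theorem}[Main results (schematic version)]\label{T:ROUGH}
Suppose that a confined smooth solution breaks down at a time $T<\infty$.
\begin{enumerate}
\item For every equation of state,
\[
\int_0^T\big\{\|\Theta\|_{L^\infty}+\|\varpi\|_{L^\infty}+\|S\|_{L^\infty}\big\}\,dt=\infty .
\]
\item For a stiff fluid, the same holds without $\Theta$. For a barotropic stiff fluid, $\int_0^T\|\varpi\|_{L^\infty}\,dt=\infty$.
\end{enumerate}
In particular, confined planar flows of a barotropic stiff fluid never break down. Moreover, planar flows of such a fluid with amplitude $\varepsilon\ll1$ are confined and smooth for times of order $\varepsilon^{-2}$.
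\end{theorem}

\subsection{Connections to the study of shock waves}

\subsubsection{Known singularities and known criteria}
Christodoulou \cite{Ch07} described shock formation in irrotational isentropic regions of relativistic flows. For Newtonian fluids there is now an extensive theory, which includes vorticity and entropy; see \cite{LS,BSV,SV,AS,KWYY}. Such shocks are confined singularities at which the vorticity and the entropy gradient stay bounded. Implosions \cite{MRRS,SWZ}, which can also carry blowup of the vorticity \cite{CCSV}, are not confined.

The classical continuation principle for confined solutions requires the whole gradient to lie in $L^1_tL^\infty_x$ \cite{Ma}. For incompressible flow, Beale, Kato and Majda \cite{BKM} showed that the vorticity suffices. For Newtonian gases, Chemin \cite{Che} obtained a criterion in terms of the divergence and curl of the velocity and the gradients of the thermodynamic variables. Part (1) of Theorem~\ref{T:ROUGH} needs no bound on the gradient of the density or of the pressure. It also faces a difficulty with no Newtonian counterpart. The relativistic div-curl system has coefficients that depend on the solution, and a priori they are only bounded. The result is similar in spirit to the breakdown criterion of Klainerman and Rodnianski \cite{KR} in general relativity.

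\subsubsection{Linear degeneracy and Majda's conjecture}
Majda \cite[p.~89]{Ma} conjectured that totally linearly degenerate systems do not form shocks: their smooth solutions should persist unless they leave every compact set of states. Among fluids, the totally linearly degenerate ones are the Chaplygin-type gases, which correspond to the exceptional equation of state discussed in \cite{Ch07,DS}, and the stiff fluids, which form the limiting case. Stiff fluids model the hard phase of dense matter \cite{Ch95}.

The multi-dimensional results toward the conjecture that we know of concern small data. They assume in addition that the flow is irrotational \cite{Br,Li} or that symmetry reduces it to one spatial dimension \cite{Go,HY}. An irrotational barotropic stiff flow solves the linear wave equation. With vorticity, however, the system is quasilinear, and the vorticity is transported by a velocity that contains the sound waves it emits and scatters. To our knowledge, Corollary~\ref{C:MAJDA} is the first proof of the conjecture for large rotational flows of a compressible fluid in two spatial dimensions.

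\subsubsection{Ingredients of the proofs}
\begin{enumerate}
\item (\textbf{An elliptic system in spacetime}). Modulo $(\Theta,\varpi,S)$, the enthalpy current solves both the flat wave equation and a nonlinear \emph{elliptic} equation in spacetime. Neither equation depends on the equation of state. Together they give a Liouville theorem, which shows that the solution has small oscillation at small scales, up to the final time.
\item (\textbf{Observability of sound}). Every sound wave has nonzero expansion. Hence the amplitude at frequency $2^j$ can be recovered by observing $(\Theta,\varpi,S)$ for a time $2^{-j}$. This is analogous to the Shizuta--Kawashima condition \cite{SK}.
\item (\textbf{Modified wave variables}). For stiff fluids, the sources in the wave equation are carried by the flow, which is slower than sound. We subtract from the wave variable the field that moves along with these sources. Doing so twice gains two derivatives and leads to an $H^2$ estimate that is \emph{linear} in the energy. The new variables are nonlocal relatives of the modified fluid variables of \cite{DS}. The mechanism goes back to the work of Glassey and Strauss \cite{GS} on the Vlasov--Maxwell system; see also \cite{IL}.
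\end{enumerate}

We stress the limits of our results. We do not treat the Chaplygin case of Majda's conjecture. We also do not prove global existence for small rotational data, since we can guarantee confinement only for times of order $\varepsilon^{-2}$.

\section{A first-order formulation of the equations and the fluid variables}\label{S:SETUP}

\subsection{Notation and conventions}
We set $\T^3=(\R/2\pi\mathbb Z)^3$, $t=x^0$ and $\eta=\operatorname{diag}(-1,1,1,1)$. Greek indices run from $0$ to $3$ and are raised and lowered with $\eta$. Latin indices run from $1$ to $3$. The antisymmetric symbol satisfies $\epsilon_{0123}=1$. We write $\partial$ for the spacetime gradient, $\nabla$ for the spatial gradient, and $\uV$ for the spatial part of $V$. Unless stated otherwise, norms are taken over $\T^3$ at a fixed time, and $\|\cdot\|_r$ is the $L^r$ norm. We identify functions on $\T^3$ with periodic functions on $\R^3$, and $\langle g\rangle$ is the mean of $g$.

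The multiplier $\Rz=-i\nabla/|\nabla|$ has symbol $\xi/|\xi|$ and annihilates constants. The Littlewood--Paley projection $P_j$, $j\ge0$, has symbol $\varphi(2^{-j}\xi)$, where $\varphi$ is smooth and supported in $\{1/2\le|\xi|\le2\}$, and $g=\langle g\rangle+\sum_jP_jg$. We fix a smooth $\phi\geq0$ supported in the unit ball of $\R^3$, with integral $1$, and we set $\phi_r=r^{-3}\phi(\cdot/r)$.

\subsection{Definitions of the fluid variables}
The four-velocity $u$ is future-directed, with $u_\kappa u^\kappa=-1$. We denote the proper energy density, pressure, number density, entropy per particle and temperature by $\rho,p,n,s,\theta$. The enthalpy $H=(\rho+p)/n$ satisfies $dH=dp/n+\theta\,ds$, and we set $h=\ln H$. The speed of sound is given by $c^2=\partial p/\partial\rho|_s$. We assume that $\rho,p,n,\theta,c$ are smooth functions of $(h,s)$ on an open set $\mathcal O\subset\R^2$, on which $n>0$ and $0<c\le1$.

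\begin{definition}[Enthalpy current, expansion, vorticity and entropy gradient]
As in \cite{DS} for $\varpi$ and $S$, we set
\[
W_\alpha=Hu_\alpha,\qquad \Theta=\partial_\kappa u^\kappa,\qquad
\varpi^\alpha=-\epsilon^{\alpha\beta\gamma\delta}u_\beta\partial_\gamma W_\delta,\qquad S_\alpha=\partial_\alpha s .
\]
\end{definition}

The array $U=(W,s)$ determines the state of the fluid. It ranges over the open set $\mathcal H$ on which $W$ is future-directed and timelike and $(h,s)\in\mathcal O$.

\begin{definition}[Confined solutions]
A smooth solution on $[0,T)\times\T^3$ is \emph{confined} if $U$ takes its values in a compact subset of $\mathcal H$.
\end{definition}

Constants denoted by $C$ may depend on this compact set and on the equation of state.

\subsection{A standard first-order formulation}
The relativistic Euler equations are
\begin{equation}\label{E:EULER}
u^\kappa\partial_\kappa h+c^2\Theta=0,\qquad
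u^\kappa\partial_\kappa W_\alpha+\partial_\alpha H-\theta S_\alpha=0,\qquad
u^\kappa S_\kappa=0 .
\end{equation}
For smooth solutions, they are equivalent to the conservation of $nu^\alpha$ and of $T^{\alpha\beta}=(\rho+p)u^\alpha u^\beta+p\eta^{\alpha\beta}$; see \cite[Section~2]{DS}. They form a symmetrizable hyperbolic system, so smooth data with values in $\mathcal H$ launch a unique smooth solution. We will use the following standard facts \cite[Theorem~2.2 and its proof]{Ma}.

\begin{proposition}[Standard continuation principle]\label{P:STANDARD}
Let $U$ be a confined smooth solution on $[0,T)\times\T^3$, with $T<\infty$. For $0\le t_0\le t<T$, we have
\begin{equation}\label{E:H3}
\|U(t)\|_{H^3}\le C\big(1+\|U(t_0)\|_{H^3}\big)\exp\Big(C\int_{t_0}^t\|\nabla U\|_\infty\,dt'\Big).
\end{equation}
If $\int_0^T\|\nabla U\|_\infty\,dt<\infty$, then $U$ extends as a smooth solution past $T$.
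\end{proposition}

\subsection{Stiff fluids}

\begin{definition}[Stiff equations of state]
The fluid is \emph{stiff} if $p=\rho-f(s)$ for a smooth function $f$, so that $c\equiv1$. It is in addition \emph{barotropic} if $f$ is constant. For a stiff fluid we set
\[
V^\alpha=\sqrt{\rho+p}\;u^\alpha,\qquad v=\uV/V^0,\qquad \Omega=\Curl\uV .
\]
\end{definition}

Note that $|v|<1$, and that $|v|$ is bounded away from $1$ for confined solutions.

\section{The main results}\label{S:MAIN}

\begin{theorem}[Breakdown criterion for an arbitrary equation of state]\label{T:GENERAL}
Let $T<\infty$. A confined smooth solution of \eqref{E:EULER} on $[0,T)\times\T^3$ extends smoothly past $T$ if and only if
\begin{equation}\label{E:CRITGENERAL}
\int_0^T\big\{\|\Theta\|_\infty+\|\varpi\|_\infty+\|S\|_\infty\big\}\,dt<\infty .
\end{equation}
\end{theorem}

\begin{theorem}[Breakdown criterion for stiff fluids]\label{T:STIFF}
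Let $p=\rho-f(s)$ and $T<\infty$. A confined smooth solution of \eqref{E:EULER} on $[0,T)\times\T^3$ extends smoothly past $T$ if and only if
\begin{equation}\label{E:CRITSTIFF}
\int_0^T\big\{\|\varpi\|_\infty+\|f'(s)S\|_\infty\big\}\,dt<\infty .
\end{equation}
\end{theorem}

We call a flow \emph{planar} if it is independent of $x^3$ and $u^3=0$.

\begin{corollary}[Majda's conjecture for barotropic stiff fluids]\label{C:MAJDA}
Consider a smooth flow of a barotropic stiff fluid on $[0,T)$, $T<\infty$, of any size. Assume that it is planar on $\T^3$, or that it is axisymmetric without swirl on $\R^3$ and initially constant outside a ball. If the flow is confined, then it extends smoothly past $T$.
\end{corollary}

\begin{theorem}[Long-time existence with vorticity]\label{T:LONG}
Let $p=\rho$, with all values $\rho>0$ allowed, and let $\overline V=(1,0,0,0)$. There are constants $\varepsilon_0,\delta,C>0$ with the following property. If smooth planar data satisfy $\|V(0)-\overline V\|_{H^3}\le\varepsilon\le\varepsilon_0$, then the solution is smooth for $0\le t\le\delta\varepsilon^{-2}$, and $\|V(t)-\overline V\|_\infty\le C\varepsilon$ on this interval.
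\end{theorem}

The ``only if'' statements are trivial. We prove Theorem~\ref{T:GENERAL} in Sect.\,\ref{S:GENERAL}, Theorem~\ref{T:STIFF} and Corollary~\ref{C:MAJDA} in Sect.\,\ref{S:STIFF}, and Theorem~\ref{T:LONG} in Sect.\,\ref{S:LONG}.

\begin{remark}[On the hypotheses]
For a genuinely nonlinear equation of state, $\Theta$ cannot be removed from \eqref{E:CRITGENERAL}. Indeed, compressive plane simple waves are confined, have $\varpi=S=0$, and form shocks. If $\mathcal O=\R^2$, then \eqref{E:EULER} and \eqref{E:CRITGENERAL} bound $h$ and $s$, so that confinement in Theorem~\ref{T:GENERAL} only means that $u^0$ is bounded.

Confinement cannot be removed from Corollary~\ref{C:MAJDA}. For $p=\rho$, the planar irrotational solution
\[
V^0=1-\tfrac35\sin t\,(\cos x^1+\cos x^2),\qquad \uV=\tfrac35\cos t\,(\sin x^1,\sin x^2,0)
\]
is timelike at $t=0$ but ceases to be so before $t=\pi/2$.
\end{remark}

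\begin{remark}[On the time scale in Theorem~\ref{T:LONG}]
For genuinely nonlinear fluids, periodic plane waves of amplitude $\varepsilon$ form shocks at times of order $\varepsilon^{-1}$. This is also the turnover time of the vorticity, so Theorem~\ref{T:LONG} covers about $\varepsilon^{-1}$ turnovers. For comparison, approximating a Newtonian gas on $\R^2$ by an incompressible flow reaches about $\ln\ln\varepsilon^{-1}$ turnovers \cite{DH}.
\end{remark}

\section{Preliminary identities and a reduction}

\begin{lemma}[Identities for the enthalpy current]\label{L:ID}
For timelike $W$, set $F^\alpha(W)=-W^\alpha/(W_\kappa W^\kappa)$. Smooth solutions of \eqref{E:EULER} satisfy
\begin{align}
\partial_\alpha W_\beta-\partial_\beta W_\alpha&=\epsilon_{\alpha\beta\gamma\delta}u^\gamma\varpi^\delta+\theta(S_\alpha u_\beta-S_\beta u_\alpha),\label{E:CURLW}\\
\partial_\kappa W^\kappa&=H(1-c^2)\Theta,\label{E:DIVW}\\
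\partial_\kappa F^\kappa(W)&=H^{-1}(1+c^2)\Theta.\label{E:DIVF}
\end{align}
Moreover, the following matrix is positive definite:
\begin{equation}\label{E:DF}
\frac{\partial F^\alpha}{\partial W_\beta}=H^{-2}(\eta^{\alpha\beta}+2u^\alpha u^\beta).
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{E:CURLW} is proved in \cite[Lemma~4.1]{DS}. Since $W^\kappa=Hu^\kappa$ and $F^\kappa=H^{-1}u^\kappa$, identities \eqref{E:DIVW} and \eqref{E:DIVF} follow from the first equation in \eqref{E:EULER}. Formula \eqref{E:DF} is a direct computation. In the rest frame of $u$, its right-hand side is $H^{-2}$ times the identity.
\end{proof}

The next lemma is a form of the logarithmic argument of \cite{BKM}; compare \cite{Pl}.

\begin{lemma}[Reduction to dyadic estimates]\label{L:REDUCTION}
Let $U$ be a confined smooth solution on $[0,T)\times\T^3$, with $T<\infty$. Suppose that for each $\varepsilon>0$ there are $t_0<T$ and $C_\varepsilon<\infty$ such that
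\begin{equation}\label{E:DYADIC}
\sum_{j=0}^J\int_{t_0}^T2^j\|P_jU\|_\infty\,dt\le\varepsilon J+C_\varepsilon\qquad\text{for all }J .
\end{equation}
Then $\int_0^T\|\nabla U\|_\infty\,dt<\infty$, and $U$ extends smoothly past $T$.
\end{lemma}

\begin{proof}
Let $N(t)=2+\sup_{[t_0,t]}\|U\|_{H^3}$. On $[t_0,t]$, Bernstein's inequality gives
\[
\|\nabla U\|_\infty\le C\sum_{j\le J}2^j\|P_jU\|_\infty+C2^{-J/2}N(t).
\]
Taking $J=\lceil2\log_2N(t)\rceil$, we get $\int_{t_0}^t\|\nabla U\|_\infty\le C\varepsilon\ln N(t)+C'_\varepsilon$. By \eqref{E:H3}, $N(t)\le C''_\varepsilon N(t)^{C\varepsilon}$, where $C$ is independent of $\varepsilon$. Choosing $C\varepsilon\le1/2$, we see that $N$ is bounded. Proposition~\ref{P:STANDARD} now applies.
\end{proof}

\section{The elliptic system and the proof of Theorem~\ref{T:GENERAL}}\label{S:GENERAL}

In this section, $B(t)$ denotes the integrand in \eqref{E:CRITGENERAL}, and we assume that $B\in L^1(0,T)$. By Lemma~\ref{L:ID},
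\begin{equation}\label{E:OVER}
|dW|+|\partial_\kappa W^\kappa|+|\partial_\kappa F^\kappa(W)|\le CB(t).
\end{equation}
Let $\mathcal W$ be the closed convex hull of the range of $W$. It is a compact set of future-directed timelike vectors. By \eqref{E:DF}, $F$ is strongly monotone on $\mathcal W$.

For $T/2\le t<T$ and $2^{-j}\le T/2$, we define $\overline W_j=\phi_{2^{-j}}*W$, the convolution being in space, and
\begin{align*}
b_j(t)&=\int_{t-2^{-j}}^tB\,dt',\\
E_j(t)&=\sup_x\int_{-1}^0\int_{\R^3}\frac{|W(t+2^{-j}\tau,x+2^{-j}y)-\overline W_j(t,x)|^2}{(1+|y|)^{6}}\,dy\,d\tau,\\
o_j(t)&=\sup_{|y|\le2^{-j}}\|W(t,\cdot+y)-W(t,\cdot)\|_\infty .
\end{align*}
By \eqref{E:OVER}, $\partial_tW_i-\partial_iW_0$ and $\partial_tW_0-\partial_iW_i$ are $O(B)$. Hence
\begin{equation}\label{E:DTAVERAGE}
|\partial_t\overline W_j|\le C(2^jo_j+B).
\end{equation}
We also have $|W(t',x+2^{-j}y)-\overline W_j(t',x)|\le C(1+|y|)o_j(t')$. Combining these two bounds and using the Cauchy--Schwarz inequality, we obtain
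\begin{equation}\label{E:EXCESS}
E_j(t)\le C2^j\int_{t-2^{-j}}^to_j^2\,dt'+Cb_j(t)^2 .
\end{equation}

\subsection{Vanishing oscillation up to the final time}

\begin{lemma}[Vanishing mean oscillation]\label{L:VMO}
We have
\[
\delta_j:=\sup_{T/2\le t<T}E_j(t)^{1/2}\to0\qquad\text{as }j\to\infty .
\]
\end{lemma}

\begin{proof}
Take any $j_m\to\infty$, $t_m\in[T/2,T)$ and $x_m\in\T^3$, and set
\[
W_m(\tau,y)=W(t_m+2^{-j_m}\tau,\,x_m+2^{-j_m}y),\qquad\tau\le0 .
\]
These fields take values in $\mathcal W$, and their domains exhaust $\{\tau\le0\}$. By \eqref{E:OVER} and the integrability of $B$, the quantities $dW_m$, $\partial_\kappa W_m^\kappa$ and $\partial_\kappa F^\kappa(W_m)$ tend to zero in $L^1([-R,0];L^\infty(\R^3))$ for every $R$. We pass to a subsequence along which $W_m\rightharpoonup W_\infty$ weakly-$*$.

\smallskip
\noindent$\bullet$ \textbf{Strong convergence}. The sequences $dW_m$ and $\partial_\kappa F^\kappa(W_m)$ are bounded in $L^1_{\rm loc}$ and in $W^{-1,\infty}$. By Murat's lemma, they are precompact in $H^{-1}_{\rm loc}$. The div-curl lemma (see \cite{Ev} for both results) then gives
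\[
(W_m-W_\infty)_\kappa\,\{F^\kappa(W_m)-F^\kappa(W_\infty)\}\to0
\]
in the sense of distributions. By strong monotonicity, $W_m\to W_\infty$ in $L^2_{\rm loc}$. Thus, on $\{\tau<0\}$,
\[
dW_\infty=0,\qquad\partial_\kappa W_\infty^\kappa=0,\qquad\partial_\kappa F^\kappa(W_\infty)=0 .
\]

\smallskip
\noindent$\bullet$ \textbf{The limit is constant}. Write $W_\infty=d\Phi$, with $\Phi$ Lipschitz. By \eqref{E:DF}, the equation $\partial_\kappa F^\kappa(d\Phi)=0$ is uniformly elliptic in the four variables $(\tau,y)$. We apply the De Giorgi--Nash theorem to difference quotients of $\Phi$, and then Schauder estimates \cite[Chapters~6 and~8]{GT}. After rescaling, this shows that $W_\infty$ is smooth, with
\[
|\partial^kW_\infty|\le C_k|\tau|^{-k}.
\]
On the other hand, $dW_\infty=0$ and $\partial_\kappa W_\infty^\kappa=0$ imply that each component of $\partial W_\infty$ solves the flat wave equation. Kirchhoff's formula with data at time $-R$ gives, for $-R<\tau<0$,
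\[
|\partial W_\infty(\tau,y)|\le C\sup|\partial W_\infty(-R,\cdot)|+CR\sup|\partial^2W_\infty(-R,\cdot)|\le C/R .
\]
Letting $R\to\infty$, we conclude that $W_\infty$ is constant.

\smallskip
\noindent$\bullet$ \textbf{Conclusion}. By \eqref{E:DTAVERAGE}, the functions $\tau\mapsto(\phi*W_m)(\tau,0)$ are equicontinuous on $[-1,0]$. They converge to $W_\infty$ in $L^2(-1,0)$, and hence at $\tau=0$. That is, $\overline W_{j_m}(t_m,x_m)\to W_\infty$. Since $W_m$ is bounded and the weight is integrable, the integral in the definition of $E_{j_m}(t_m)$, evaluated at $x_m$, tends to zero along the subsequence. As the original sequence was arbitrary, the lemma follows.
\end{proof}

\subsection{Recovering the solution from the expansion and the vorticity}

\begin{lemma}[Observability at frequency $2^j$]\label{L:OBS}
We have
\begin{equation}\label{E:OBS}
\|P_jW(t)\|_\infty\le Cb_j(t)+CE_j(t).
\end{equation}
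\end{lemma}

\begin{proof}
Fix $(t,x)$. Let $\overline W=\overline W_j(t,x)\in\mathcal W$, and write $\overline W=\overline H\overline u$ with $\overline u$ of unit length. On $[-1,0]\times\R^3$, define the one-form
\[
w(\tau,y)=W(t+2^{-j}\tau,x+2^{-j}y)-\overline W .
\]
If $P$ is the multiplier on $\R^3$ with symbol $\varphi$, then $P_jW(t,x)=Pw(0,0)$.

We write $g\equiv g'$ if $\|g-g'\|_{L^1_\tau L^\infty_y}\le Cb_j(t)$. On functions with frequencies in $\operatorname{supp}\varphi$, any multiplier that is smooth away from the origin acts as convolution with a Schwartz function. It therefore preserves this relation. All multipliers below obey bounds that are uniform for $\overline W\in\mathcal W$.

\smallskip
\noindent$\bullet$ \textbf{The hyperbolic equations}. By \eqref{E:OVER}, $dw\equiv0$ and $\partial_\kappa w^\kappa\equiv0$. Set
\[
z_\pm=P(w_0\pm\Rz\cdot\uw),\qquad w^\perp=P\{\uw-\Rz(\Rz\cdot\uw)\}.
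\]
Then $(\partial_\tau\mp i|\nabla|)z_\pm\equiv0$, $w^\perp\equiv0$ and $\partial_\tau w^\perp\equiv0$. Hence, for $-1\le\tau\le0$,
\begin{equation}\label{E:FREE}
\|w^\perp(0)\|_\infty+\|z_\pm(\tau)-e^{\pm i\tau|\nabla|}z_\pm(0)\|_\infty\le Cb_j(t).
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{The observed quantity}. Let $\Xi=(\overline u^0)^{-2}\,\overline u^\alpha\overline u^\beta\partial_\alpha w_\beta$. By \eqref{E:DF},
\[
2(\overline u^0)^2\,\Xi=\overline H^2\,\partial_\alpha\Big\{\frac{\partial F^\alpha}{\partial W_\beta}(\overline W)\,w_\beta\Big\}-\partial_\kappa w^\kappa .
\]
We Taylor-expand $F$ on the convex set $\mathcal W$ and use \eqref{E:OVER} to obtain
\begin{equation}\label{E:XIQUAD}
\Xi\equiv\partial_\alpha Q^\alpha,\qquad|Q|\le C|w|^2 .
\end{equation}
Next, let $\nu$ be the multiplier $\overline u^a\Rz_a/\overline u^0$. Its symbol is real, and its absolute value is bounded away from $1$. In the definition of $\Xi$, we substitute $\partial_\tau w_0\equiv\Div\uw$, $\partial_\tau\uw\equiv\nabla w_0$ and $P\uw\equiv P\Rz(\Rz\cdot\uw)$. This gives
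\begin{equation}\label{E:XIWAVE}
\begin{split}
P\Xi&\equiv i|\nabla|P\{(1+\nu^2)\Rz\cdot\uw+2\nu w_0\}\\
&=\tfrac i2|\nabla|\{(1+\nu)^2z_+-(1-\nu)^2z_-\}.
\end{split}
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{Separating the two waves}. Fix $\chi\in C_c^\infty(-1,0)$ with integral $1$, and define
\[
m_\pm(\tau,\xi)=e^{\pm i\tau|\xi|}\,\partial_\tau\big(\chi(\tau)e^{\mp2i\tau|\xi|}\big).
\]
Then $\int m_\pm e^{\mp i\tau|\xi|}\,d\tau=0$ and $\int m_\pm e^{\pm i\tau|\xi|}\,d\tau=\mp2i|\xi|$. We apply the multiplier $m_\pm(\tau,\cdot)$ to \eqref{E:XIWAVE}, integrate in $\tau$, and use \eqref{E:FREE}. The result is
\[
\Big\||\nabla|^2(1\pm\nu)^2z_\pm(0)-\int_{-1}^0m_\pm P\Xi\,d\tau\Big\|_\infty\le Cb_j(t).
\]
We now invert $|\nabla|^2(1\pm\nu)^2$ and reassemble $Pw$ from $z_\pm$ and $w^\perp$. We find that
\[
|Pw(0,0)|\le Cb_j(t)+\Big|\int_{-1}^0\int_{\R^3}K\,\Xi\,dy\,d\tau\Big|,
\]
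where $K$ is a vector-valued Schwartz function supported in $\operatorname{supp}\chi\times\R^3$. Finally, we insert \eqref{E:XIQUAD} and integrate by parts. Since $|\partial K|\le C(1+|y|)^{-6}$, this yields \eqref{E:OBS}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:GENERAL}}
Fix $T/2<t_0<t_1<T$ and set $I=[t_0,t_1]$. Define
\[
\beta=\int_{t_0}^TB\,dt,\qquad
\alpha_j=2^{j/2}\|P_jW\|_{L^2(I;L^\infty)},\qquad
\widetilde\alpha_j=\sum_{k\ge0}2^{-|j-k|/2}\alpha_k .
\]
Below, $C$ is independent of $t_0$ and $t_1$, while $C_0$ may depend on $t_0$ but not on $t_1$. We set $\beta_j=\beta+C_02^{-j}$, and we take $j$ so large that $t_0-2^{-j}\ge T/2$.

The solution is smooth up to time $t_0$. Hence $B\le C_0$ and $o_j\le C_02^{-j}$ on $[T/2,t_0]$. It follows that $b_j\le\beta_j$ on $I$ and that
\[
2^j\|b_j\|_{L^1(I)}\le\beta_j,\qquad2^{j/2}\|b_j\|_{L^2(I)}\le\beta_j .
\]
The bound $o_j\le C\sum_k\min(1,2^{k-j})\|P_kW\|_\infty$ gives $2^{j/2}\|o_j\|_{L^2(I)}\le C\widetilde\alpha_j$. Integrating \eqref{E:EXCESS} over $I$, we therefore obtain
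\begin{equation}\label{E:EXCESSL1}
2^j\|E_j\|_{L^1(I)}\le C(\widetilde\alpha_j+\beta_j)^2 .
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{The $L^2_t$ estimate}. We use $E_j\le\delta_jE_j^{1/2}$ in \eqref{E:OBS} and take the $L^2(I)$ norm. By \eqref{E:EXCESSL1},
\begin{equation}\label{E:ALPHA}
\alpha_j\le C\beta_j+C\delta_j\widetilde\alpha_j .
\end{equation}
Since $t_1<T$, we know that $\sup_j\alpha_j<\infty$. By Lemma~\ref{L:VMO}, there is a $j_1$, independent of $t_1$, such that the last term in \eqref{E:ALPHA} is at most $\frac12\sup_k\alpha_k$ for $j\ge j_1$. For $j<j_1$, confinement gives $\alpha_j\le C2^{j_1/2}$. Hence $\sup_j\alpha_j$ is bounded independently of $t_1$.

We may thus let $t_1\to T$ and take $I=[t_0,T)$ from now on. Since $\delta_j\to0$, \eqref{E:ALPHA} yields $\limsup_j\alpha_j\le C\beta$. It follows that $\limsup_j\widetilde\alpha_j\le C\beta$.

\smallskip
\noindent$\bullet$ \textbf{The $L^1_t$ estimate}. We now integrate \eqref{E:OBS} over $I$ and use \eqref{E:EXCESSL1} once more:
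\[
\limsup_{j\to\infty}\int_{t_0}^T2^j\|P_jW\|_\infty\,dt\le C(\beta+\beta^2).
\]
For the entropy, we simply have $2^j\|P_js\|_\infty\le CB$. Each term on LHS~\eqref{E:DYADIC} is finite by confinement, and $\beta\to0$ as $t_0\to T$. Therefore \eqref{E:DYADIC} holds, and Lemma~\ref{L:REDUCTION} completes the proof. \qed

\section{The modified wave variables and the proof of Theorem~\ref{T:STIFF}}\label{S:STIFF}

In this section the fluid is stiff and the solution is confined. We regard $f=f(s)$ as an unknown, and we define
\[
Dg=\partial_tg+v\cdot\nabla g,\qquad\Dt g=\partial_tg+\partial_a(v^ag).
\]
Note that $\Dt(g_1g_2)=(Dg_1)g_2+g_1\Dt g_2$ and $D\nabla g=\nabla Dg-(\nabla v^a)\partial_ag$.

\subsection{The wave-transport system}
We have $T^{\alpha\beta}=V^\alpha V^\beta+p\eta^{\alpha\beta}$ and $p=\frac12\{(V^0)^2-|\uV|^2-f\}$. Moreover, $Df=0$. Contracting $\partial_\kappa T^{\alpha\kappa}=0$ with $V_\alpha$ gives $\partial_\kappa V^\kappa=0$, and hence $V^\kappa\partial_\kappa V_\alpha=-\partial_\alpha p$. In components,
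\begin{gather}
DV^0=-V^0\Div v,\qquad V^0D\uV=-\nabla p,\label{E:MATERIAL}\\
\partial_tV^0+\Div\uV=0,\qquad\partial_t\uV+\nabla V^0=v\times\Omega+\frac{\nabla f}{2V^0}.\label{E:ACOUSTIC}
\end{gather}
Taking the curl of the last equation and the gradient of $Df=0$, we obtain
\begin{equation}\label{E:TRANSPORT}
\begin{split}
\Dt\Omega&=\Omega\cdot\nabla v+\nabla\Big(\frac1{2V^0}\Big)\times\nabla f,\\
\Dt\nabla f&=(\Div v)\nabla f-(\nabla v^a)\partial_af .
\end{split}
\end{equation}
We set
\[
\Psi=(\Omega,\nabla f),\qquad B(t)=\|\Psi\|_\infty,\qquad G=|\nabla V|+|\nabla f| .
\]

The pair $(V,f)$ itself solves \eqref{E:EULER}, for the equation of state $\rho=\frac12(n^2+s)$, with $V$ in the role of $W$ and $f$ in the role of $s$. For the original fluid, the relations $2p=nH-f$ and $dp=n\,dH$ at fixed $s$ show that $n/H$ is locally a function of $s$. Since $V=(n/H)^{1/2}W$, the vorticity of $V$ equals $(n/H)^{1/2}\varpi$. Applying \eqref{E:CURLW} to $(V,f)$, we conclude that
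\begin{equation}\label{E:BCOMPARE}
B\le C\|\varpi\|_\infty+C\|f'(s)S\|_\infty .
\end{equation}

For an array $g$, we define the array $g'=(\Dt g,\;DV\otimes g)$.

\begin{lemma}[Derivatives along the flow]\label{L:POINTWISE}
The following pointwise bounds hold:
\begin{gather*}
|\partial V|+|\Psi|\le CG,\qquad|D^2V|\le C(|\nabla DV|+G^2),\\
|\Psi'|\le CG|\Psi|,\qquad|\Psi''|\le C(|\nabla DV|+G^2)|\Psi| .
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{E:ACOUSTIC}. Applying $D$ to \eqref{E:MATERIAL} gives
\begin{equation}\label{E:DDV}
D^2V^0=-V^0\Div Dv+O(G^2),\qquad V^0D^2\uV=-\nabla Dp+O(G^2).
\end{equation}
Since $Dp=V^0DV^0-\uV\cdot D\uV$ and $v$ is a smooth function of $V$, the second bound follows.

By \eqref{E:TRANSPORT}, $\Dt\Psi$ is bilinear in $(\nabla V,\Psi)$, with coefficients that are smooth in $V$. This gives the third bound. Applying $\Dt$ to $\Psi'$ produces terms of three types: $O(G^2)\Psi$, $(D\nabla V)\Psi$ and $(D^2V)\Psi$. The last bound follows.
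\end{proof}

\subsection{A symbol calculus along the flow}
For $k\ge0$, let $\mathcal S^{-k}$ be the class of array-valued functions $\sigma(\xi,V)$ that are smooth for $\xi\ne0$ and $V$ future-directed timelike, and homogeneous of degree $-k$ in $\xi$. At each time, we define
\[
\Op(\sigma)g\,(x)=\sum_{\xi\in\mathbb Z^3\setminus\{0\}}e^{i\xi\cdot x}\,(2\pi)^{-3}\int_{\T^3}e^{-i\xi\cdot y}\,\sigma(\xi,V(y))\,g(y)\,dy .
\]
Because the flow is slower than sound, the symbol
\[
\lambda(\xi,V)=i(|\xi|-\xi\cdot v)
\]
never vanishes. Division by $\lambda$ thus maps $\mathcal S^{-k}$ to $\mathcal S^{-k-1}$. We write $\sigma'=(\sigma,\partial_V\sigma)$, so that $\sigma'g'=\sigma\Dt g+(\partial_V\sigma\cdot DV)g$.

\begin{lemma}[Properties of $\Op$]\label{L:OP}
For $\sigma\in\mathcal S^{-k}$, we have
\begin{gather}
(\partial_t+i|\nabla|)\Op(\sigma)g=\Op(\lambda\sigma)g+\Op(\sigma')g',\label{E:RULE}\\
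\|\Op(\sigma)g\|_{W^{k,r}}\le C\|g\|_r\qquad(r=2,4),\label{E:CZ}\\
\|P_j\Op(\sigma)g\|_\infty\le C2^{-kj+3j/r}\|g\|_r\qquad(r=4,\infty).\label{E:BERN}
\end{gather}
If $k=1$, then also
\begin{equation}\label{E:COMM}
\|\nabla D\Op(\sigma)g\|_2\le C\|g'\|_2+C\|\nabla V\|_4\|g\|_4 .
\end{equation}
\end{lemma}

\begin{proof}
To obtain \eqref{E:RULE}, we use $\frac d{dt}\int g_1g_2=\int\{(Dg_1)g_2+g_1\Dt g_2\}$ with $g_1=e^{-i\xi\cdot y}\sigma$ and $g_2=g$.

Next, we cut $\sigma$ off outside a neighborhood of the range of $V$ and expand it in a Fourier series in $V$. This gives
\[
\Op(\sigma)g=\sum_lA_lg_l,\qquad g_l=e^{il\cdot V}g,
\]
where $l$ ranges over a lattice. The $A_l$ are Fourier multipliers, homogeneous of degree $-k$, and each $C^m$ norm of their symbols on the unit sphere decays rapidly in $l$. The Mikhlin and Bernstein inequalities now give \eqref{E:CZ} and \eqref{E:BERN}.

Finally, let $k=1$. We have $DA_lg_l=A_l\Dt g_l+[v^a,\partial_aA_l]g_l$. Summing in $l$ and differentiating, we find
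\[
\partial_bD\Op(\sigma)g=\partial_b\Op(\sigma')g'+\sum_l\big\{(\partial_bv^a)\,\partial_aA_lg_l+[v^a,\partial_a\partial_bA_l]g_l\big\}.
\]
We bound the first two terms by \eqref{E:CZ} and the Mikhlin inequality. For the third, we use Calder\'on's commutator theorem \cite{Ca}. It states that if $A$ is a multiplier whose symbol is smooth away from the origin and homogeneous of degree $1$, then
\[
\|[b,A]g\|_2\le C\|\nabla b\|_4\|g\|_4,
\]
with $C$ controlled by finitely many derivatives of the symbol on the unit sphere.\footnote{The theorem is stated on $\R^3$. It passes to $\T^3$ by localization, because the periodic and Euclidean kernels differ by a smooth function near the origin, and one may assume that $b$ has mean zero.} This proves \eqref{E:COMM}.
\end{proof}

\subsection{The modified wave variables}
Define the complex scalar
\[
z=V^0-\langle V^0\rangle+\Rz\cdot\uV .
\]
By \eqref{E:ACOUSTIC}, it solves the half-wave equation
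\[
(\partial_t+i|\nabla|)z=\Rz\cdot\Big(v\times\Omega+\frac{\nabla f}{2V^0}\Big)=:\Op(\sigma_0)\Psi,\qquad\sigma_0\in\mathcal S^0 .
\]

\begin{definition}[Modified wave variables]
Let $\sigma_1=\sigma_0/\lambda\in\mathcal S^{-1}$ and $\sigma_2=-\sigma_1'/\lambda\in\mathcal S^{-2}$. We set
\[
z_1=z-\Op(\sigma_1)\Psi,\qquad z_2=z_1-\Op(\sigma_2)\Psi' .
\]
\end{definition}

By \eqref{E:RULE}, these variables satisfy
\begin{align}
(\partial_t+i|\nabla|)z_1&=-\Op(\sigma_1')\Psi',\label{E:Z1}\\
(\partial_t+i|\nabla|)z_2&=-\Op(\sigma_2')\Psi''=:\mathcal F .\label{E:Z2}
\end{align}
The operator $\Rz$ maps real functions to imaginary ones. Hence
\[
V^0-\langle V^0\rangle=\re z,\qquad\uV-\langle\uV\rangle=\re(\Rz z)+|\nabla|^{-2}\Curl\Omega .
\]
With $\mathcal M=(1,\Rz)$, we can therefore write
\begin{equation}\label{E:SPLIT}
V=V_1+V_2,\qquad V_1=\langle V\rangle+\re\mathcal Mz_1,\qquad V_2=\re\Op(\sigma_*)\Psi,
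\end{equation}
for some $\sigma_*\in\mathcal S^{-1}$. In particular, by \eqref{E:CZ},
\begin{equation}\label{E:SPLITBOUNDS}
\|\nabla V_2\|_4\le C\|\Psi\|_4,\qquad\|\nabla z_1\|_4\le C\|G\|_4 .
\end{equation}

\subsection{A linear energy estimate}
Our energy is
\[
Y=\|z_2\|_{H^2}+\|\Psi\|_4^2 .
\]
It does not control two derivatives of $V$, nor any derivative of the vorticity. It does, however, control the gradient of the acceleration.

\begin{lemma}[Coerciveness of the energy]\label{L:COERCIVE}
We have
\begin{equation}\label{E:COERCIVE}
\|G\|_4^2+\|z_1\|_{H^2}+\|\nabla DV\|_2\le CY .
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the Hardy--Littlewood maximal operator. For every $r>0$,
\[
|\nabla V_1-\phi_r*\nabla V_1|\le CrM(\nabla^2V_1),\qquad
|\phi_r*\nabla V_1|\le\frac Cr\|V\|_\infty+CM(\nabla V_2).
\]
Optimizing in $r$ and using that $V$ is bounded, we get
\[
|\nabla V_1|\le CM(\nabla^2V_1)^{1/2}+CM(\nabla V_2).
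\]
By the maximal theorem and \eqref{E:SPLITBOUNDS}, it follows that
\[
\|G\|_4^2\le C\|z_1\|_{H^2}+C\|\Psi\|_4^2 .
\]
On the other hand, \eqref{E:CZ} and Lemma~\ref{L:POINTWISE} give
\begin{equation}\label{E:Z1Z2}
\|z_1-z_2\|_{H^2}\le C\|\Psi'\|_2\le C\|G\|_4\|\Psi\|_4 .
\end{equation}
These two inequalities and Young's inequality bound the first two terms in \eqref{E:COERCIVE}.

For the third term, \eqref{E:Z1} gives
\[
D\mathcal Mz_1=-i|\nabla|\mathcal Mz_1-\mathcal M\Op(\sigma_1')\Psi'+v\cdot\nabla\mathcal Mz_1 .
\]
Hence, by \eqref{E:CZ} and \eqref{E:SPLITBOUNDS}, $\|\nabla DV_1\|_2\le C\|z_1\|_{H^2}+C\|G\|_4^2$. Finally, \eqref{E:COMM} gives $\|\nabla DV_2\|_2\le C\|G\|_4\|\Psi\|_4$.
\end{proof}

\begin{proposition}[A priori estimate]\label{P:ENERGY}
We have $\|\mathcal F\|_{H^2}\le CBY$ and
\begin{equation}\label{E:ENERGY}
Y(t)\le Y(0)\exp\Big(C\int_0^tB\,dt'\Big).
\end{equation}
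\end{proposition}

\begin{proof}
By \eqref{E:CZ} and Lemmas~\ref{L:POINTWISE} and~\ref{L:COERCIVE},
\[
\|\mathcal F\|_{H^2}\le C\|\Psi''\|_2\le CB\big(\|\nabla DV\|_2+\|G\|_4^2\big)\le CBY .
\]
Since $e^{-it|\nabla|}$ is unitary on $H^2$, this bounds the growth rate of $\|z_2\|_{H^2}$. Next, \eqref{E:TRANSPORT} gives
\[
\frac d{dt}\|\Psi\|_4^4\le C\int|\nabla V||\Psi|^4\,dx\le CB\|G\|_4\|\Psi\|_4^3\le CBY\|\Psi\|_4^2 .
\]
Thus the growth rate of $\|\Psi\|_4^2$ is also at most $CBY$. Gronwall's inequality yields \eqref{E:ENERGY}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:STIFF}}
By \eqref{E:CRITSTIFF} and \eqref{E:BCOMPARE}, $B\in L^1(0,T)$. By Proposition~\ref{P:ENERGY}, $Y$ is bounded on $[0,T)$ and $\mathcal F\in L^1([0,T);H^2)$. In this proof, $C$ may depend on these bounds, but not on $t_0$. We take $T-t_0\le1$ and verify \eqref{E:DYADIC} for the pair $(V,f)$.

We first recall the endpoint Strichartz estimate with logarithmic loss:
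\begin{equation}\label{E:STRICHARTZ}
\|e^{-it|\nabla|}P_jg\|_{L^2([0,1];L^\infty)}\le C2^j\sqrt{1+j}\,\|P_jg\|_2 .
\end{equation}
Indeed, on $\R^3$ the kernel of $e^{-it|\nabla|}$, smoothly localized to frequencies of size $2^j$, is bounded by
\[
C2^{3j}(1+2^j|t|)^{-1}\big(1+2^j\big||x|-|t|\big|\big)^{-4}.
\]
For $|t|\le1$, its periodization is therefore at most $C2^{3j}(1+2^j|t|)^{-1}$. This function has $L^1(-1,1)$ norm at most $C2^{2j}(1+j)$, and the $TT^*$ argument gives \eqref{E:STRICHARTZ}.

Now set
\[
\gamma_j=2^{2j}\Big\{\|P_jz_2(t_0)\|_2+\int_{t_0}^T\|P_j\mathcal F\|_2\,dt\Big\}.
\]
By Minkowski's inequality, $\sum_j\gamma_j^2\le C$. By \eqref{E:Z2}, Duhamel's formula, \eqref{E:STRICHARTZ} and the Cauchy--Schwarz inequality in $t$ and in $j$,
\[
\sum_{j\le J}\int_{t_0}^T2^j\|P_jz_2\|_\infty\,dt\le C\sqrt{T-t_0}\sum_{j\le J}\sqrt{1+j}\,\gamma_j\le C\sqrt{T-t_0}\,(J+1).
\]
Thus the loss in \eqref{E:STRICHARTZ} is exactly the loss that Lemma~\ref{L:REDUCTION} permits.

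For the remaining parts of \eqref{E:SPLIT}, we use \eqref{E:BERN} and the bound $\|\Psi'\|_4\le CB\|G\|_4\le CB$:
\[
2^j\|P_j\Op(\sigma_2)\Psi'\|_\infty+2^j\|P_jV_2\|_\infty+2^j\|P_jf\|_\infty\le CB .
\]
Altogether,
\[
\sum_{j\le J}\int_{t_0}^T2^j\|P_j(V,f)\|_\infty\,dt\le C(J+1)\Big\{\sqrt{T-t_0}+\int_{t_0}^TB\,dt\Big\}.
\]
The factor in braces tends to zero as $t_0\to T$. We apply Lemma~\ref{L:REDUCTION} to $(V,f)$, which solves \eqref{E:EULER} as noted above, and obtain $\int_0^T\|\nabla V\|_\infty\,dt<\infty$. The equation $Ds=0$ then shows that $\nabla s$ is bounded. Hence $\int_0^T\|\nabla U\|_\infty\,dt<\infty$, and Proposition~\ref{P:STANDARD} completes the proof. \qed

\subsection{Proof of Corollary~\ref{C:MAJDA}}
Here $f$ is constant. From \eqref{E:TRANSPORT} and $\Dt V^0=0$, we obtain
\begin{equation}\label{E:HELMHOLTZ}
D(\Omega/V^0)=(\Omega/V^0)\cdot\nabla v .
\end{equation}
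For planar flows, $\Omega$ is parallel to $\partial_3$ and RHS~\eqref{E:HELMHOLTZ} vanishes. Hence $\Omega$ is bounded.

For axisymmetric flows without swirl, $\Omega$ is azimuthal. If $r$ is the distance to the axis and $\omega$ is the azimuthal component of $\Omega$, then \eqref{E:HELMHOLTZ} reads $D\{\omega/(rV^0)\}=0$. The quantity in braces is initially bounded, because the data are smooth. By finite speed of propagation, $r$ is bounded on the support of $\Omega$ for $t<T$. Hence $\Omega$ is again bounded. For the same reason, we may regard the solution as periodic with a large period, and then rescale it to $\T^3$.

In both cases, \eqref{E:ACOUSTIC} gives $|dV|\le C|\Omega|$, so $\varpi$ is bounded. Theorem~\ref{T:STIFF} now applies. \qed

\section{Long-time existence for small planar flows}\label{S:LONG}

We now prove Theorem~\ref{T:LONG}. Here $f=0$ and $\Dt\Omega=0$, so we may identify $\Psi$ with $\Omega$ and $\Psi'$ with $DV\otimes\Omega$. Proposition~\ref{P:ENERGY} allows the energy to grow at the rate $\varepsilon$. We will show that the leading term cancels, because the force $v\times\Omega$ does no work.

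By Sobolev embedding and \eqref{E:CZ}, the data satisfy $\|\Omega(0)\|_\infty\le C\varepsilon$ and $\|\Delta z_2(0)\|_2\le C_0\varepsilon$ for some constant $C_0$. We make the bootstrap assumptions
\begin{equation}\label{E:BOOT}
\|V-\overline V\|_\infty\le\tfrac14,\qquad\|\Delta z_2\|_2\le2C_0\varepsilon .
\end{equation}
Under these assumptions the solution is confined, and by Corollary~\ref{C:MAJDA} it stays smooth as long as they hold.

\smallskip
\noindent$\bullet$ \textbf{Consequences of the bootstrap assumptions}. Equation \eqref{E:HELMHOLTZ} gives $\|\Omega\|_\infty\le C\varepsilon$. By \eqref{E:ACOUSTIC}, $\|V-\overline V\|_2$ is conserved. By \eqref{E:SPLIT}, Sobolev embedding and \eqref{E:Z1Z2},
\[
\|\nabla V\|_4\le C\|z_1\|_{H^2}+C\varepsilon,\qquad\|z_1\|_{H^2}\le C\varepsilon+C\varepsilon\|\nabla V\|_4 .
\]
For small $\varepsilon$, we deduce from these bounds and Lemmas~\ref{L:POINTWISE} and~\ref{L:COERCIVE} that
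\begin{equation}\label{E:SMALL}
\|V-\overline V\|_\infty+\|\nabla V\|_4+\|z_1\|_{H^2}+\|\nabla DV\|_2+\|D^2V\|_2\le C\varepsilon .
\end{equation}
In particular, this improves the first assumption in \eqref{E:BOOT}. Below, $O(\varepsilon^k)$ refers to the $L^2$ norm.

\smallskip
\noindent$\bullet$ \textbf{The leading part of the source}. By \eqref{E:Z2},
\[
\mathcal F=-\Op(\sigma_2)(D^2V\otimes\Omega)-\Op(\partial_V\sigma_2)(DV\otimes DV\otimes\Omega).
\]
The symbol $\sigma_0$ vanishes at $V=\overline V$. Computing from the definitions, we find that for every four-vector $X$,
\[
\sigma_2(\xi,\overline V)(X\otimes\Omega)=|\xi|^{-3}\,\xi\cdot(\underline X\times\Omega).
\]
Moreover, $\sigma_2(\xi,V)-\sigma_2(\xi,\overline V)$ is the product of $V-\overline V$ and a symbol in $\mathcal S^{-2}$. Therefore, by \eqref{E:CZ} and \eqref{E:SMALL},
\begin{equation}\label{E:LEADF}
|\nabla|^2\mathcal F=-\Rz\cdot(D^2\uV\times\Omega)+O(\varepsilon^3).
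\end{equation}

\smallskip
\noindent$\bullet$ \textbf{The leading part of $D^2\uV$}. From \eqref{E:DDV} and \eqref{E:SMALL}, we get $D^2\uV=-\nabla DV^0+O(\varepsilon^2)$. Recall that
\[
V^0=\langle V^0\rangle+\re z_1+\re\Op(\sigma_1)\Omega .
\]
By \eqref{E:COMM}, $\nabla D\Op(\sigma_1)\Omega=O(\varepsilon^2)$. By \eqref{E:Z1}, \eqref{E:Z1Z2} and \eqref{E:SMALL},
\[
\nabla Dz_1=-i|\nabla|\nabla z_2+O(\varepsilon^2)=\Rz|\nabla|^2z_2+O(\varepsilon^2).
\]
Hence
\begin{equation}\label{E:LEADV}
D^2\uV=-a+O(\varepsilon^2),\qquad a:=\re\big(\Rz|\nabla|^2z_2\big).
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{The cancellation}. The operator $\Rz$ is self-adjoint. Thus \eqref{E:Z2}, \eqref{E:LEADF} and \eqref{E:LEADV} give
\begin{align*}
\frac12\frac d{dt}\|\Delta z_2\|_2^2&=\re\int\overline{|\nabla|^2z_2}\;|\nabla|^2\mathcal F\,dx\\
&\le\int a\cdot(a\times\Omega)\,dx+C\varepsilon^4=C\varepsilon^4 .
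\end{align*}
It follows that $\|\Delta z_2(t)\|_2^2\le C_0^2\varepsilon^2+C\varepsilon^4t$. If $\delta$ is small, this improves the second assumption in \eqref{E:BOOT} for $t\le\delta\varepsilon^{-2}$. A continuity argument and \eqref{E:SMALL} complete the proof of Theorem~\ref{T:LONG}. \qed

\end{document}
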